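\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eul}{\widehat{\chi}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Casson invariant conjecture for hypersurfaces]{The Casson invariant conjecture for hypersurface singularities with an irreducible section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an isolated surface singularity in $\C^3$ with integral homology sphere link is of splice type as soon as one hyperplane section, or the exceptional curve of the normalized blow-up, is irreducible. It follows that the renormalized Euler characteristic of the link is one eighth of the signature of the Milnor fiber. This covers all such hypersurfaces of multiplicity at most four. We also show that the semigroup conjecture of Neumann and Wahl fails in codimension two.
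\end{abstract}

\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS} showed that the renormalized Euler characteristic $\Eul=\chi(HF_{\rm red})-d/2$ of an integral homology sphere is its Casson invariant $\lambda$. Rustamov \cite{Ru} identified $\Eul$ with the Seiberg-Witten invariant for every rational homology sphere.

For links of surface singularities, the common value of these invariants was expected to have an algebro-geometric meaning \cite{NN}. For a hypersurface with Milnor fiber $\mathcal F$ it should be $\sign(\mathcal F)/8$. This is false for rational homology spheres \cite{LMN}. For integral homology spheres it is the hypersurface case of the Casson invariant conjecture of Neumann and Wahl \cite{NW1}. The equality is known for Brieskorn singularities \cite{FS}, for suspensions $z^n+f(x,y)$ \cite{NW1} and for Newton nondegenerate hypersurfaces \cite{Sig}. The most general result is that of N\'emethi and Okuma \cite{NO}, who prove it for singularities of splice type. Each of these theorems assumes that the equations have a special form, and Neumann and Wahl asked whether the splice form is forced by the topology \cite{NW2}, \cite{Wa}. Their end curve theorem produces this form from one suitable function for every leaf of the resolution graph.

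In this paper we show that for a hypersurface a single irreducible hyperplane section suffices, whatever knot it cuts out. The conjecture thus holds for $f(x,y)+z\,g(x,y,z)$ with $f$ irreducible and $g$ arbitrary. The closest earlier result, by Mart\'in-Morales and Vos \cite{MV}, treats one explicit family of surfaces containing a monomial curve with plane semigroup. We also prove the conjecture when the normalized blow-up has irreducible exceptional curve, which is automatic in multiplicity at most four. We fall short of the full hypersurface conjecture. What remains open is whether this curve can be reducible for a hypersurface with integral homology sphere link. In codimension two it can, and our example disproves the semigroup conjecture \cite[Conjecture 1]{NW2}.

The proof degenerates the singularity to graded rings, using the monomial curves of Teissier \cite{Te} and key polynomials in the manner of MacLane and Abhyankar-Moh. The vanishing of $H_1$ of the link survives these degenerations. It forces the graded rings to have the shape that Neumann and Wahl found at the nodes of a splice diagram.

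Section 2 collects the facts we need. Section 3 states the main theorem and derives its consequences, and Section 4 contains its proof.

\section{Preliminaries}

\noindent{\bf Links and splice type.}
Let $X$ be a normal surface singularity with local ring $(\cO,\mm)$, whose link $M$ is an integral homology sphere. The graph of a good resolution is a tree of rational curves with unimodular intersection form. An \emph{end curve function} for a leaf is a function with reduced zero divisor whose strict transform meets the exceptional set once, transversally, on the curve of that leaf. We use two theorems.
\begin{itemize}
\item \cite{NW2} $X$ is a complete intersection of splice type if and only if every leaf of the minimal good resolution has an end curve function. These functions then generate $\mm$.
\item \cite{NO} If $X$ is of splice type, then $\lambda(M)=\sign(\mathcal F)/8$. Here $\lambda(\Sigma(2,3,5))=-1$.
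\end{itemize}
It is enough to find end curve functions on some good resolution. Indeed, contracting a $(-1)$-curve creates a new leaf only if that curve was a leaf, and then its function serves for the new leaf.

\medskip
\noindent{\bf Brieskorn rings.}
Graded rings are finitely generated, positively graded $\C$-algebras. Degrees may be rational. When isotropy groups of the $\C^*$-action are mentioned, we rescale the degrees to generate $\Z$. A \emph{prime} is a homogeneous prime element up to a scalar, and an \emph{orbit} is a one-dimensional orbit.

A \emph{Brieskorn ring} is a normal two-dimensional graded domain $R$ whose link is an integral homology sphere. The following facts are classical \cite{Mo}, \cite{Ne}. The ring $R$ is factorial, and its primes correspond to its orbits, that is, to the points of $\Proj R\cong\mathbb P^1$. Let $a(\xi)$ be the order of the isotropy group on $\xi=0$, and call $\xi$ \emph{exceptional} if $a(\xi)>1$. The numbers $a(\xi)$ are pairwise coprime. If $D$ is their product, the elements $\xi^{a(\xi)}$ lie in the two-dimensional space $R_D$. Any $n\geq2$ distinct primes which include the exceptional ones generate $R$, subject to the $n-2$ linear relations among their powers $\xi^{a(\xi)}$. Conversely, a ring with such a presentation, with $n\geq3$ and all exponents at least $2$, is Brieskorn exactly when the exponents are pairwise coprime.

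If $t$ is the coordinate on the normalization of the curve $\xi=0$, then $\deg t=a(\xi)$ and $D=\deg\xi\deg t$. With any scaling of the degrees,
\begin{equation}\label{eq:hilb}
\dim R_{\leq k}\sim \frac{k^2}{2\deg\xi\,\deg t}.
\end{equation}

\medskip
\noindent{\bf Plane semigroups.}
For a numerical semigroup $\Gamma\subset\N$, let $\delta(\Gamma)$ be the number of gaps and $\phi(\Gamma)\geq-1$ the largest integer outside $\Gamma$. In a complete intersection presentation of $\C[\Gamma]$, the degrees of the relations minus the degrees of the generators add up to $\phi(\Gamma)$.

We call $\Gamma$ \emph{plane} if it is the value semigroup of a plane branch. Equivalently, it has generators $\gamma_0<\dots<\gamma_g$ with
$$n_i=\frac{\gcd(\gamma_0,\dots,\gamma_{i-1})}{\gcd(\gamma_0,\dots,\gamma_i)}\geq2\quad(1\leq i\leq g),\qquad \gamma_{i+1}>n_i\gamma_i\quad(1\leq i<g).$$
Then $\C[\Gamma]=\C[z_0,\dots,z_g]/(B_1,\dots,B_g)$, where $B_i$ is $z_i^{n_i}$ minus a monomial in $z_0,\dots,z_{i-1}$, see \cite{Te}. Put $d(\Gamma)=n_g\gamma_g$ and $d(\N)=0$. If $e\geq2$ and $k>e\,d(\Gamma)$ are coprime, then $\langle e\Gamma,k\rangle$ is again plane, with $d\leq ek$.

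\medskip
\noindent{\bf Weighted presentations.}
A \emph{weighted presentation} of a surface germ $X$ is a presentation $\cO=\C\{x_1,\dots,x_n\}/(f_1,\dots,f_{n-2})$, with positive rational weights $w_j$, such that the initial forms of the $f_i$ define a two-dimensional ring $G$. This \emph{initial ring} is the associated graded ring of the weight filtration. Any homogeneous complete intersection presentation of $G$ lifts to a weighted presentation with the same filtration.

Scale the weights to be coprime integers and let $d_i$ be the weight of $f_i$. The equations
$$\eps^{-d_i}f_i(\eps^{w_1}x_1,\dots,\eps^{w_n}x_n)=0$$
define a three-dimensional complete intersection $\cX$, whose fiber over $\eps=0$ is $\Spec G$. The weighted blow-up of $X$ is $(\cX\setminus\{x=0\})/\C^*$.

Suppose $X$ is normal and $G$ is a domain. Then the filtration comes from a valuation $v$, and the weighted blow-up $X_v$ is normal, with one exceptional curve $E_v=\Proj G$. By adjunction, a generator of $\omega_X$ has a pole of order $\sum d_i-\sum w_j+1$ along $E_v$. A fixed power $\mm^N$ makes this form regular on every resolution. Hence, with any scaling,
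\begin{equation}\label{eq:bound}
\sum d_i-\sum w_j<N\,v(h)\qquad\text{for all }h\in\mm,
\end{equation}
where $N$ depends only on $X$.

\medskip
\noindent{\bf Two further results.}
By the Lin-Zaidenberg theorem \cite{LZ}, together with \cite{AM} in the smooth case, an injective polynomial map $\C\to\C^2$ has the form $\sigma\mapsto((\sigma-c)^p,(\sigma-c)^q)$ in suitable polynomial coordinates on $\C^2$. By Siersma \cite{Si}, if a function on $(\C^3,0)$ has critical locus of dimension at most one, then $b_1$ of its Milnor fiber is at most the sum of the transversal Milnor numbers of the branches of that locus.

\section{Splice type theorem and its applications}

The central result is the following.

\begin{theorem}\label{main}
Let $X$ be a normal surface singularity with integral homology sphere link. Assume one of the following.
\begin{enumerate}
\item Some function cuts out on $X$ a reduced irreducible curve whose value semigroup is plane.
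\item $X$ is a hypersurface, and the normalized blow-up of $\mm$ has irreducible exceptional curve.
\end{enumerate}
Then $X$ is a complete intersection of splice type.
\end{theorem}

\begin{cor}\label{cor:cic}
For $X$ as above,
$$\Eul(M)=\lambda(M)=\frac{\sign(\mathcal F)}{8}=-p_g(X)-\frac{K^2+s}{8},$$
where $K$ is the canonical cycle of a good resolution with $s$ exceptional curves.
\end{cor}
\begin{proof}
The three equalities are \cite{OS}, \cite{NO} and the Laufer-Durfee formula.
\end{proof}

\begin{theorem}
An isolated hypersurface singularity with integral homology sphere link is of splice type if and only if, in some coordinates, its equation is $f(x,y)+z\,g(x,y,z)$ with $f$ irreducible in $\C\{x,y\}$. All such singularities satisfy the Casson invariant conjecture.
\end{theorem}
\begin{proof}
For such an equation, $z$ satisfies the first hypothesis of Theorem \ref{main}. Conversely, the end curve functions of a splice type singularity generate $\mm$, so one of them is a coordinate.
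\end{proof}

\begin{theorem}
Every isolated hypersurface singularity of multiplicity at most four with integral homology sphere link is of splice type and satisfies the Casson invariant conjecture.
\end{theorem}
\begin{proof}
Take a good resolution on which $\mm$ generates $\cO(-Z)$. Let $E_i^*$ be the cycles with $E_i^*\cdot E_j=-\delta_{ij}$. Then $Z=\sum_{i=1}^r b_iE_i^*$ with $b_i\geq1$, where $E_1,\dots,E_r$ are the curves which survive on the normalized blow-up. The matrix $\ell_{ij}=-E_i^*\cdot E_j^*$ is positive definite with positive entries, and these are integers by unimodularity. If $r\geq2$, then $\ell_{11}\ell_{22}>\ell_{12}^2\geq1$. The multiplicity is then
$$-Z^2\geq\ell_{11}+2\ell_{12}+\ell_{22}\geq5.$$
So $r=1$, and the second hypothesis of Theorem \ref{main} holds.
\end{proof}

The case $r\geq2$ does occur in codimension two, and there even the topology need not be that of a splice type singularity. Our example perturbs a double structure on the open swallowtail of Arnold and Givental. The double structure comes from a matrix with a symmetric block, as in the theory of self-linked ideals \cite{KU}. The matrix is adapted from Okuma's equations for a non-Gorenstein elliptic singularity.

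\begin{theorem}
There is an isolated complete intersection surface singularity in $\C^4$ whose minimal resolution has a single exceptional curve $C$. The curve $C$ is rational, has three cusps of types $(2,3)$, $(2,3)$, $(2,9)$, and satisfies $C^2=-1$. The link is an integral homology sphere which violates the semigroup condition.
\end{theorem}
\begin{proof}
Give $w,x,y,z$ the weights $2,3,4,5$, and put
\begin{gather*}
q=y-3w^2+\eps wx,\qquad c=x^2+6wy-2w^3,\\
F_1=yc-z^2,\qquad F_2=yq^2-2xzq+cx^2,\\
m_1=yq-xz,\qquad m_2=zq-xc.
\end{gather*}
Then $m_1^2=yF_2-x^2F_1$ and $m_2^2=cF_2-q^2F_1$. For $\eps=0$ the $F_i$ and $m_i$ vanish on the image $S$ of the map
$$(\xi,w)\longmapsto\big(w,\ \xi^3-3w\xi,\ \xi^4-2w\xi^2,\ \xi(\xi^2+w)(\xi^2-2w)\big),$$
because $q/x=z/y=c/z=(\xi^2+w)/\xi$ there. Put $\kappa=\xi^2-w$. On $S$ we have $y+w^2=\kappa^2$ and $x^2+3wy-w^3=\kappa^3$. It follows that the map is injective. It is an immersion except along $\kappa=0$, where $S$ has an ordinary cuspidal edge. The open sets $x\neq0$ and $c\neq0$ cover $S\setminus0$.

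On these sets the ideal $(F_1,F_2)$ equals $(F_2,m_1^2)$ and $(F_1,m_2^2)$ respectively. For $\eps=0$ it defines a complete intersection of weighted degree $10\cdot12/120=1$, while $S$ has degree $1/2$. So this complete intersection is supported on $S$, and $(F_2,m_1)$ and $(F_1,m_2)$ define the reduced surface $S$ on the two sets.

Put $\ell=\xi^2-10w$. The polynomial $\xi^2\ell^9=(\kappa+w)(\kappa-9w)^9$ has no term linear in $\kappa$, so it is a polynomial in $w,y,x^2$. It vanishes at $\xi=0$. Hence on $S$ it equals $y\psi_2-x^2\psi_1$, with $\psi_1,\psi_2$ of weights $14,16$. For a general constant $\beta$, define $\cX$ by
$$F_1=\eps^4\psi_1,\qquad F_2=\eps^4\psi_2',\qquad\text{where }\psi_2'=\psi_2+\beta\eps xw^7,$$
and let $X$ be the fiber $\eps=1$. On the two open sets adjoin $e_i=m_i/\eps^2$. We obtain the systems
\begin{align*}
F_2&=\eps^4\psi_2', & m_1&=\eps^2e_1, & e_1^2&=y\psi_2'-x^2\psi_1,\\
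F_1&=\eps^4\psi_1, & m_2&=\eps^2e_2, & e_2^2&=c\psi_2'-q^2\psi_1.
\end{align*}
The fiber $\eps=0$ is parametrized bijectively by $(\xi,\eta)\in\C^2\setminus0$, with $\eta^2=\ell$, $e_1=\xi\eta^9$ and $e_2=(\xi^2+w)\eta^9$. It is smooth except for $(2,3)$ cusps along the two lines $\kappa=0$ and a $(2,9)$ cusp along $\eta=0$.

The total space is smooth along these lines too. At $\kappa=0$ we have $\partial_zF_1\neq0$, $\partial_\eps F_1=0$, $\partial_\eps m_1=wxy\neq0$ and $e_1\neq0$. At $\eta=0$ the surface $S$ is smooth, and for general $\beta$ the third equation can be solved for $\eps$. The action of $\C^*$ is free, since $\xi$ and $\eta$ have weight one. So the quotient is a resolution of $X$ with the stated curve $C$, and $C^2=-1$.

As $C$ is homeomorphic to a sphere, the link is an integral homology sphere. In the minimal good resolution $C$ is a node whose three branches are resolution graphs of plane cusps, each of determinant $1$. The semigroup condition of \cite{NW2} at this node would require $1\in\langle2,3\rangle$.
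\end{proof}

In this example $\mm$ has two simple base points on $C$, the zeros of $w=(\xi^2-\eta^2)/10$, so $r=2$.

\section{Proof of the splice type theorem}

Call a surface germ or a two-dimensional graded ring \emph{$H_1$-trivial} if its link has $H_1(\,\cdot\,;\Z)=0$. The link need not be a manifold.

\begin{lemma}\label{degen}
If $X$ is $H_1$-trivial, then so is the initial ring of any weighted presentation of $X$.
\end{lemma}
\begin{proof}
Let $L$ and $L_0$ be the links of $X$ and of $X_0=\Spec G$, and take coefficients in $k=\Z/p$. Since $\cX$ is a complete intersection, $k_{\cX}[3]$ is perverse. Let $k_{X_0}\to\Psi\to\Phi$ be the triangle of nearby and vanishing cycles of the function $\eps$. Then $\Phi[2]$ is perverse as well; see \cite[Chapter 5]{Di} for both facts. Therefore $H^1_{\{0\}}(\Phi)=0$, and $H^1(L_0)=H^2_{\{0\}}(X_0)$ injects into $H^2_{\{0\}}(\Psi)$.

The last group is $H^2_c$ of the open Milnor fiber of $\eps$. If we use a weighted homogeneous distance function, this fiber is the intersection of $X$ with a small open ball, that is, an open cone on $L$. So the group is $H^1(L)=0$. Thus $H^1(L_0;\Z/p)=0$ for every prime $p$.
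\end{proof}

In particular, let $G$ be a graded complete intersection and let $F\in G[z]$ be monic and homogeneous. If $G[z]/(F)$ is $H_1$-trivial then so is $G$, because lowering the weight of $z$ gives the initial ring $G[z]/(z^n)$.

\begin{lemma}\label{normal}
Let $G$ be an $H_1$-trivial graded domain with normalization $R$. Then $\Spec R\to\Spec G$ is bijective and $R$ is a Brieskorn ring.
\end{lemma}
\begin{proof}
The map of links $\tilde L\to L$ is a homeomorphism outside finite unions of circles $\tilde A\to A$. Both links are connected, so $H_1(L)$ surjects onto the group $H_1(L,\tilde L)\cong H_1(A,\tilde A)$ of the mapping cone. This group therefore vanishes. So each circle of $A$ is covered by one circle, with degree one.
\end{proof}

The next lemma is a homogeneous case of L\^e's conjecture on injective germs.

\begin{lemma}\label{pqr}
There is no injective map $\C^2\to\C^3$ whose components are binary forms of pairwise coprime degrees $p,q,r\geq2$.
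\end{lemma}
\begin{proof}
The image would be a surface $\Phi=0$, weighted homogeneous of degree $d=pqr$, as comparison of Hilbert functions shows. It contains no coordinate axis, because $\C^*$ acts freely on $\C^2\setminus0$. So it defines a curve $C$ in the smooth part of $\mathbb P=\mathbb P(p,q,r)$, and $C$ is homeomorphic to a sphere. By adjunction the Milnor numbers of $C$ add up to
$$2p_a(C)=2+d-p-q-r.$$

The group $\mu_d$ acts on the connected affine surface $U=\{\Phi=1\}$, freely away from the three axes. The quotient $\mathbb P\setminus C$ has Euler characteristic $1$. Hence $\chi(U)=-2d+pq+pr+qr$. Siersma's bound gives
$$1+2d-pq-pr-qr=1-\chi(U)\leq b_1(U)\leq2+d-p-q-r.$$
This says $(p-1)(q-1)(r-1)\leq0$, a contradiction.
\end{proof}

We now describe the graded rings that will occur. Let $R$ be a Brieskorn ring, and let $\xi_1,\dots,\xi_n$, $n\geq2$, be a list of distinct primes including the exceptional ones. Write $a_i=a(\xi_i)$. Let $\Gamma_1,\dots,\Gamma_n$ be complete intersection numerical semigroups, and if $n\geq3$ assume $a_i\in\Gamma_i$ for all $i$. We call
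$$G=\C[\,\xi_i^{\gamma}:\ 1\leq i\leq n,\ \gamma\in\Gamma_i\,]\subset R$$
a \emph{standard ring}.

Consider the quotient of $\bigotimes_i\C[\Gamma_i]$ by the $n-2$ linear relations among the $\xi_i^{a_i}$. It is a complete intersection, it is homeomorphic to $\Spec R$, and it agrees with $\Spec R$ where no $\xi_i$ vanishes. So it is a domain and equals $G$. This has the following consequences.
\begin{itemize}
\item The transversal singularity of $G$ along $\xi_i=0$ is $\C[\Gamma_i]$, and $G$ is smooth along the other orbits.
\item Setting the generators of $\C[\Gamma_1]$ equal to zero gives an irreducible, generically reduced complete intersection curve. This is a monomial curve $\C[\Delta]\subset\C[t]$, with $t$ as in \eqref{eq:hilb}.
\item $G$ is free over $\C[\Gamma_1]$, and $G\otimes_{\C[\Gamma_1]}\C[\xi_1]$ is again a standard subring of $R$. By faithful flatness, $\xi_1^k\in G$ only if $k\in\Gamma_1$.
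\end{itemize}

An \emph{elementary extension of $G$ along a prime $\xi$} is a ring $G[z]/(z^e-\xi^k)$, with $e\geq2$ and $\xi^k\in G$, which is an $H_1$-trivial domain.

\begin{lemma}\label{elem}
An elementary extension of a standard ring along $\xi$ is standard. If $\Gamma$ is the semigroup of $\xi$ (taken to be $\N$ if $\xi$ is not listed), then $\xi$ is replaced by $\xi^{1/e}$ with semigroup $\langle e\Gamma,k\rangle$. The other listed primes are old ones and keep their semigroups.
\end{lemma}
\begin{proof}
First, an unlisted $\xi$ can be added to the list with semigroup $\N$. This is clear if $n\geq3$. If $n=2$, then $\xi=\xi_1^{a_1}+c\,\xi_2^{a_2}$ with $c\neq0$, and expanding $\xi^k\in\C[\Gamma_1]\otimes\C[\Gamma_2]$ shows that $a_i\in\Gamma_i$. So let $\xi=\xi_1$. Then $k\in\Gamma_1$, and $\gcd(e,k)=1$ because the extension is a domain. Hence $\C[\Gamma_1][z]/(z^e-\xi^k)=\C[\langle e\Gamma_1,k\rangle]$, and the normalization of the extension is $R[\sigma]/(\sigma^e-\xi)$.

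If $n\geq3$ and $a_i=1$ for some $i\neq1$, then $\Gamma_i=\N$ and the generator $\xi_i$ is redundant. Delete it, and repeat as long as possible. If we reach $n=2$, the claim is immediate. Otherwise $R[\sigma]$ is presented with the exponents $ea_1,a_2,\dots,a_n$, all at least $2$. By Lemma \ref{normal} they are pairwise coprime, so they are the isotropy orders of the primes $\sigma,\xi_2,\dots,\xi_n$. Finally, $ea_1\in e\Gamma_1$.
\end{proof}

The following lemma is the key step.

\begin{lemma}\label{monic}
Let $G$ be standard with normalization $R$, and let $F\in G[z]$ be homogeneous and monic, of degree at least $2$ in $z$. Suppose $G'=G[z]/(F)$ is an $H_1$-trivial domain, and assume one of the following.
\begin{enumerate}
\item[(a)] $G$ has a homogeneous system of parameters of degrees at most $\deg z$.
\item[(b)] Some prime $t$ of $R$ remains prime in the normalization of $G'$, and some homogeneous element of $G$ of positive degree at most $\deg z$ is not divisible by $t$.
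\end{enumerate}
Then $G'$ is obtained from $G$ by one or two elementary extensions, and the second is not along the prime created by the first. The adjoined elements have degree at least $\deg z$, and the relations have degree at most $\deg F$.
\end{lemma}
\begin{proof}
Let $e$ be the order of $\deg z$ modulo the group generated by the degrees of $G$. Then $F=\Phi(Z)$ with $Z=z^e$. The domain $G''=G[Z]/(\Phi)$ is $H_1$-trivial by Lemma \ref{degen}; let $R''$ be its normalization. If $e>1$, the orbits of $G'$ on which $z$ vanishes have isotropy orders divisible by $e$. By Lemma \ref{normal} there is only one of them, so $Z$ is a power of a prime of $R''$. This proves the lemma if $\Phi$ is linear.

Let $\Phi$ have degree $m\geq2$ in $Z$. The map $\Spec R''\to\Spec R\times\C$ is injective, and $\Proj R''\to\Proj R$ is a map of rational curves of degree $m$. Let $n(\xi)$ be the number of orbits over $\xi=0$. By the Riemann-Hurwitz formula, any three distinct primes satisfy
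\begin{equation}\label{eq:RH}
n(\xi_1)+n(\xi_2)+n(\xi_3)\geq m+2.
\end{equation}

Let $\xi$ be exceptional, and put $a=a(\xi)$ and $b=\gcd(a,\deg Z)$. By injectivity, at most one orbit over $\xi$ has $Z=0$. That orbit has isotropy order $a$, and the others have isotropy order $b$. If $b>1$, coprimality in $R''$ gives $n(\xi)=1$. If $b=1$, the orbits with $Z\neq0$ have ramification index divisible by $a$. In both cases
\begin{equation}\label{eq:count}
n(\xi)\leq1+(m-1)/a,
\end{equation}
and at most one exceptional orbit lies over $\xi$.

\smallskip
\emph{Some prime $t$ has $n(t)=1$.} Under (b) we take the given prime. Under (a), suppose there is none. Then $b=1$ for every exceptional prime. Let $I$ be the set of exceptional primes over which $Z$ has no zero, so that $n(\xi)\leq m/a(\xi)$ for $\xi\in I$. By \eqref{eq:hilb},
$$m=D(R)/D(R'')=\prod_{\xi\in I}a(\xi).$$
Hence $I$ contains two primes $\xi_1,\xi_2$.

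If $\xi_3$ is any third exceptional prime, then \eqref{eq:RH} and \eqref{eq:count} give
$$m\Big(\frac1{a(\xi_1)}+\frac1{a(\xi_2)}+\frac1{a(\xi_3)}-1\Big)>1.$$
So the three orders are $2,3,5$, and $m>30$. But then there is a fourth exceptional prime, and using it as $\xi_3$ is contradictory. Thus $R=\C[\xi_1,\xi_2]$ and $R''$ is a polynomial ring with generators of degree one. The degrees of $\xi_1,\xi_2,Z$ are pairwise coprime, and they are at least $2$ by (a). This contradicts Lemma \ref{pqr}.

\smallskip
\emph{The extension $R\subset R''$ is cyclic.} If $R$ had two exceptional primes other than $t$, then \eqref{eq:RH} and \eqref{eq:count} would give $3+\frac56(m-1)\geq m+2$, which is false. So $R=\C[s,t]$. Similarly $R''=\C[\sigma,\tau]$, where $t=\tau^j$. Under either hypothesis, some element of positive degree at most $\deg Z$ is not divisible by $t$. Hence $\deg Z\geq\deg s$. We may write $s\equiv\sigma^p$ modulo $\tau$, where $m=pj$. If $p=1$, then $R''=\C[s,t^{1/m}]$.

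Let $p\geq2$. Injectivity on the line $\tau=0$ shows that, up to a scalar, $Z\equiv\sigma^q$ modulo $\tau$ with $q$ prime to $p$. Then $q>p$. On the line $\tau=1$ the map $(s,Z)$ is injective, and the degrees in $\sigma$ of the elements of $\C[s,Z]$ form the semigroup $\langle p,q\rangle$. By the Lin-Zaidenberg theorem this ring is $\C[(\sigma-c)^p,(\sigma-c)^q]$, and the image curve is $A^q=B^p$ in suitable coordinates $A,B$.

If $j\geq2$, the line $\tau=e^{2\pi i/j}$ maps injectively to the same plane $t=1$ and misses this curve. So $A^q-B^p$ is a nonzero constant on that line. This is impossible, because the nonzero level curves have positive genus. Hence $j=1$.

On the line $\tau=1$ we have $s=(\sigma-c)^p+c'$. Homogenizing and changing the coordinate $\sigma$, we find that $\sigma^p$ differs from $s$ by a scalar multiple of a power of $t$. So for every $p$ there are primes with
$$R=\C[y,\xi],\qquad R''=\C[y,\rho],\qquad \rho^m=\xi.$$

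\smallskip
\emph{Conclusion.} Let $\zeta$ be a primitive $m$-th root of unity. By injectivity, the homogeneous polynomial $Z(y,\rho)-Z(y,\zeta\rho)$ vanishes only where $\rho=0$, so it is a scalar multiple of a power of $\rho$. After rescaling, $Z=P+\rho^k$ with $P\in R$. Here $k$ is prime to $m$, again by injectivity. Thus
$$\Phi=(Z-P)^m-\xi^k.$$
Since $\Phi\in G[Z]$, we get $P\in G$ and then $\xi^k\in G$. So $G''$ is an elementary extension of $G$, and it is standard by Lemma \ref{elem}. If $e>1$, then $G'$ is an elementary extension of $G''$. Should the latter be along $\rho$, then $P=0$ and $F=z^{em}-\xi^k$ is itself elementary.
\end{proof}

A \emph{tower} is a sequence of graded rings
$$G_0=\C[\Delta][z_0],\qquad G_i=G_{i-1}[z_i]/(F_i)\quad(1\leq i\leq g).$$
Here $\C[\Delta]\subset\C[t]$ is a complete intersection monomial curve, each $F_i$ is homogeneous and monic of degree at least $2$ in $z_i$, $\deg z_1\geq\deg z_0$, and $\deg z_{i+1}>\deg F_i$.

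\begin{lemma}\label{tower}
Suppose the top ring $G_g$ of a tower is an $H_1$-trivial domain.
\begin{enumerate}
\item[(a)] If $\Delta=\N$ and $\deg t=\deg z_0$, then $G_g$ is standard with plane semigroups.
\item[(b)] If $t$ is prime in the normalization of $G_g$, then $G_g$ is standard, and all its semigroups except possibly that of $t$ are plane.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $G_i$ is a subring of $G_g$ and is $H_1$-trivial by Lemma \ref{degen}. The ring $G_0$ is standard. By Lemmas \ref{monic} and \ref{elem} and induction, so are all the $G_i$. In case (b) no extension is along $t$, and we disregard this prime.

Suppose the semigroup $\Gamma$ of each remaining prime $\xi$ of $G_{i-1}$ is plane, with $d(\Gamma)\deg\xi<\deg z_i$. Then an extension along $\xi$ supplied by Lemma \ref{monic} has $k>e\,d(\Gamma)$. So the new semigroup $\Gamma'$ is plane, and $d(\Gamma')\deg\xi^{1/e}\leq\deg F_i<\deg z_{i+1}$. This is the same assumption for $G_i$.
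\end{proof}

From now on $X$ is normal with integral homology sphere link. A \emph{model} is a valuation $v$ coming from a weighted presentation of $X$ with standard initial ring. The next lemma moves from a model into one of the singular points of its exceptional curve.

\begin{lemma}\label{step}
Let $v$ be a model, and let $\xi$ be a listed prime with plane semigroup $\Gamma\neq\N$. Then there is a model $v'$, with a prime $t$ in its Brieskorn ring, such that:
\begin{enumerate}
\item All semigroups of $v'$ except possibly that of $t$ are plane.
\item There is a normal modification of $X$ with exceptional curves $E_v$ and $E_{v'}$, which agrees with $X_v$ away from the point $\xi=0$, agrees with $X_{v'}$ away from the point $t=0$, and is toroidal where the two curves meet.
\end{enumerate}
\end{lemma}
\begin{proof}
Present the initial ring of $v$ as above. The variables are the generators $z=(z_0,\dots,z_g)$ of $\C[\Gamma]$ and the generators $x$ coming from the other semigroups. The equations are $B_1(z),\dots,B_g(z)$ and certain others. For $z=0$ these others become equations $A_k(x)$ of a curve $\C[\Delta]\subset\C[t]$. Lift this presentation to $\cO$ and scale the degrees so that $\deg t=1$. Then $z_i$ has weight $\theta_0\gamma_i$, where $\theta_0=\deg\xi$.

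Now keep the weights of $x$ and give $z_i$ the weight $\theta\gamma_i$, for rational $\theta>\theta_0$. The lifts of the other equations then have initial forms $A_k(x)$. Let $|\alpha|$ be the weight of $x^\alpha$, and put $|\beta|=\sum\beta_j\gamma_j$. A higher order term $x^\alpha z^\beta$ in the lift of $B_i$ stays of higher order if $|\beta|\geq n_i\gamma_i$. Otherwise it does so until
\begin{equation}\label{eq:theta}
\theta=\frac{|\alpha|}{n_i\gamma_i-|\beta|},
\end{equation}
a number greater than $\theta_0$. Let $\theta_1$ be the least of these numbers, or $\infty$ if there are none. For $\theta_0<\theta<\theta_1$ the initial ring is the domain $\C[\Delta]\otimes\C[\Gamma]$, which gives a valuation $v_\theta$. By \eqref{eq:bound},
\begin{equation}\label{eq:thetabound}
\theta-1\leq\phi(\Delta)+\theta\,\phi(\Gamma)<N\,v_\theta(h)\qquad(h\in\mm).
\end{equation}
Taking $h=x_1$ shows that $\theta_1$ is finite.

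At $\theta=\theta_1$ the form $B_i$ acquires terms with $|\beta|<n_i\gamma_i$. Since $\Gamma$ is plane, these involve only $z_0,\dots,z_i$ among the $z_j$, and they have degree less than $n_i$ in $z_i$. So the initial ring $G'$ is the top of a tower over $\C[\Delta][z_0]$.

This ring embeds in $G^\sharp=G'\otimes_{\C[\Delta]}\C[t]$, which is free over $\C[t]$ and satisfies $G^\sharp/(t)=\C[\Gamma]$. Hence $G^\sharp$ and $G'$ are domains, and $t$ is prime in their common normalization. By Lemmas \ref{degen} and \ref{tower}(b), the valuation $v'=v_{\theta_1}$ is a model satisfying (1).

For (2), consider $\pi=(x_1,z_0)\colon X\to\C^2$. These two functions form a system of parameters of the initial ring for every $\theta\in[\theta_0,\theta_1]$. So $\pi$ is finite, and $X_{v_\theta}$ is the normalized pull-back of the corresponding weighted blow-up of $\C^2$. Let $T$ be the toric modification of $\C^2$ given by the two rays $\theta_0$ and $\theta_1$, and take the normalized pull-back of $T$. The preimage of $z_0=0$ in $E_v$ is the point $\xi=0$, and the preimage of $x_1=0$ in $E_{v'}$ is the point $t=0$. This gives the first two claims.

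A branch of the discriminant of $\pi$ through the crossing point of the two exceptional curves of $T$ would have a rational slope $\theta\in(\theta_0,\theta_1)$. It would degenerate to a branch curve of $\C[x_1,z_0]\subset\C[\Delta]\otimes\C[\Gamma]$ different from the axes. There is no such curve. So near the crossing point the cover is branched only over the exceptional curves, and hence it is toroidal.
\end{proof}

We call $t$ the \emph{backward prime} of $v'$. Lemma \ref{step} can be applied again to any other prime of $v'$ whose semigroup is not $\N$.

\begin{lemma}\label{stop}
Every chain of such applications is finite.
\end{lemma}
\begin{proof}
Keep the notation of the last proof. Let $\xi'\neq t$ be a prime of $v'$ with semigroup $\Gamma'$, and let $t'$ be the coordinate on its orbit. The curve $\Spec G^\sharp/(t-1)$ is completed by one smooth point with Weierstrass semigroup $\Gamma$, so its arithmetic genus is $\delta(\Gamma)$. It meets the orbit $\xi'=0$ in $\deg t/\deg t'$ points, each a singularity of type $\C[\Gamma']$. Thus
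$$\frac{\deg t}{\deg t'}\,\delta(\Gamma')\leq\delta(\Gamma).$$

Along an infinite chain we would therefore have, from some point on, constant $\delta$ and $\deg t'=\deg t=1$. The ring $G^\sharp$ is free of rank $\gamma_0$ over $\C[t,z_0]$, so \eqref{eq:hilb} gives $\deg\xi'=\theta_1$. That is, each step starts at the value of $\theta$ where the previous one ended. Only finitely many semigroups have a given $\delta$, so the denominators in \eqref{eq:theta} are bounded. Hence $\theta\to\infty$.

On the other hand, let $h$ be a function whose initial form for $v'$ is a power of $t$. This form does not vanish on $\xi'=0$. So in the next step the value of $h$ does not change, and its initial form becomes a power of $t'$. The value of $h$ is therefore constant along the chain, which contradicts \eqref{eq:thetabound}.
\end{proof}

\begin{lemma}\label{start}
Under either hypothesis of Theorem \ref{main}, there is a model all of whose semigroups are plane.
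\end{lemma}
\begin{proof}
In the first case, let $u$ cut out the curve and let $\Gamma$ be its semigroup. The associated graded ring of $\cO/(u)$ is $\C[\Gamma]$. Lift its presentation to $\cO/(u)$ and then to $\cO$, with $u$ as an additional variable. If $u$ has a large weight, the initial ring is $\C[\Gamma][u]$.

In the second case we may assume that $X$ is singular. Choose generic coordinates, so that the equation $f$ is a Weierstrass polynomial in $z_1$ over $\C\{x,y\}$ whose degree is the multiplicity. Then $(x,y)$ is a reduction of $\mm$. Give $x$ and $y$ weight one. We construct a tower over $G_0=\C[x,y]$ inductively.

Suppose we have a tower of domains $G_0,\dots,G_{i-1}$ and a presentation of $X$ by equations
$$z_{l+1}=\tilde F_l(x,y,z_1,\dots,z_l)\quad(l<i),\qquad f=z_i^n+\sum_{j=1}^n c_jz_i^{n-j}=0,$$
with $n\geq2$. Here $\tilde F_l$ is monic in $z_l$, with initial form $F_l$ of the same degree $n_l$ in $z_l$. The $c_j$ are polynomials in $z_1,\dots,z_{i-1}$ over $\C\{x,y\}$, of degree less than $n_l$ in each $z_l$. We require that $\varrho=\min_j{\rm wt}(c_j)/j$ exceed $\deg F_{i-1}$, or be at least $1$ if $i=1$. This holds at the start, and $\varrho$ is finite since $f$ is reduced.

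Give $z_i$ the weight $\varrho$. The initial ring is $G_{i-1}[z_i]/(\bar f)$, with $\bar f$ monic. The weighted blow-up of $X$ is finite over the blow-up of $\C^2$, so its normalization is the normalized blow-up of $\mm$. By hypothesis its exceptional curve is irreducible. Hence $\bar f=F^{n'}$, with $F$ monic and irreducible over the fraction field of $G_{i-1}$. The coefficients of $F$ are polynomials over $\mathbb Q$ in those of $\bar f$, so $F\in G_{i-1}[z_i]$.

If $n'=1$, the initial ring is a domain at the top of a tower, and Lemmas \ref{degen} and \ref{tower}(a) finish the proof. If $n'>1$, let $z_{i+1}$ be a monic lift of $F$, expand $f$ in powers of $z_{i+1}$, and reduce the coefficients by the equations. As $\bar f=F^{n'}$, the new coefficient $c_j$ has weight greater than $j\deg F$. If $F$ is not linear, we obtain a longer tower with smaller $n$. If $F$ is linear, we use $z_{i+1}$ in place of $z_i$, and $\varrho$ increases.

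In the linear case $\varrho$ is a degree of $G_{i-1}$, so it lies in a discrete set. Infinitely many consecutive linear steps would therefore make $f$ an $n$-th power in $\C[[x,y,z_1]]$, which is impossible. So the process ends.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Start with the model of Lemma \ref{start}. Apply Lemma \ref{step} to every prime whose semigroup is not $\N$, and continue with the new models, omitting their backward primes. By Lemma \ref{stop} we obtain a finite tree of models. The modifications of Lemma \ref{step}(2) take place over distinct points and combine to a modification $Y\to X$. Its exceptional curves are the $E_v$, and it is toroidal where two of them meet.

Any other point of $E_v$ is given by a prime $\xi$ along which the initial ring is smooth. Then $\cX$ is smooth along this orbit, so near the point
$$Y\cong\C^2/\mu_{a(\xi)},$$
with coordinates $\xi,\eps$, and $E_v$ is the image of $\eps=0$. Resolving the cyclic quotient singularities of $Y$ therefore gives a good resolution of $X$.

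If such a prime $\xi$ is listed, its semigroup is $\N$, so $\xi$ is the initial form of a function $h$. The strict transform of the zero divisor of $h$ meets the exceptional set only at this point, where it is the image of the other coordinate axis. If $a(\xi)>1$, then $\xi$ is listed, and $h$ is an end curve function for the leaf at the end of the chain resolving the point.

The only other possible leaves are curves $E_v$ carrying at most one point which is singular on $Y$ or lies on another curve. Each list contains at least two primes. So on such a curve one of the remaining points is given by a listed prime with $a(\xi)=1$, and its lift is an end curve function for $E_v$.

Every leaf thus has an end curve function, and $X$ is of splice type by the end curve theorem. \qed

\end{document}
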